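\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Lis}{\mathcal L\mathrm{is}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}[1]{\mathbf{#1}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\title[Optimal complexity for the Navier--Stokes equations]{An adaptive space-time least squares method of optimal complexity for the instationary Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
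\subjclass[2020]{35Q30, 65M12, 65M15, 65T60, 65Y20, 76D05}
\keywords{Instationary Navier--Stokes equations, no-slip boundary conditions, space-time least squares, adaptive tensor product wavelet method, optimal computational complexity}

\begin{document}

\begin{abstract}
For the instationary incompressible Navier--Stokes equations with no-slip boundary conditions on an arbitrary Lipschitz polygon or polyhedron, we construct an adaptive space-time method that converges at the best possible rate in linear complexity. The method reduces a least squares functional over sparse expansions in products of temporal and divergence-free spatial wavelets. If best $N$-term approximations of the velocity converge like $N^{-s}$, and the data can be approximated at the corresponding cost, then accuracy $\eps$ is reached in $\mathcal O(\eps^{-1/s})$ operations. Under mixed regularity conditions, $s$ is arbitrarily close to the rate for a stationary problem. The result holds for data of any size in two dimensions, and in three dimensions whenever a strong solution exists.
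\end{abstract}

\maketitle

\section{Introduction}
The subject of this work is the computational complexity of the instationary incompressible Navier--Stokes equations. A main reason for treating time and space simultaneously is the prospect of a solver whose cost is proportional to the least number of unknowns that can represent the solution to the requested accuracy. With products of temporal and spatial basis functions, this number can be nearly as small as for a stationary problem.

For linear parabolic equations such a solver was given in \cite{SS09}, see also \cite{RS19}. Recent finite element results for the heat equation include quasi-optimality under local refinement \cite{DSS25}, and instance optimality for the error estimator on time-slab meshes \cite{FGN26}.

For incompressible flow much less is known. In \cite{GS22}, G.~Gantner and R.~Stevenson derived a first order system least squares formulation of the Stokes equations that gives quasi-best approximations from every conforming trial space. It requires slip conditions and an $H^1$-bounded Leray projector, and their experiments suggest that it fails for no-slip conditions and at re-entrant corners. They also point to the difficulty of constructing divergence-free trial spaces. An optimal adaptive Stokes solver on the hypercube with slip conditions was obtained in \cite{Ste11}.

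The formulations of the Navier--Stokes equations in \cite{GSS14,SS17} were designed as a basis for optimal adaptive methods. To our knowledge, no such method has been established on any domain. A central obstacle is the convective term. The theory for nonlinear problems in \cite{CDD03} rests on trees of isotropic wavelets, and does not apply to tensor products. The algorithm in \cite{SS11} does apply to them, but it computes an interpolant of the nonlinearity on a prescribed index set. The method in \cite{DLLS16} concerns the stationary equations.

Our main result, Theorem~\ref{thm:main}, provides an optimal solver for the Navier--Stokes equations with no-slip conditions on every Lipschitz polytope in two or three dimensions. Up to a constant factor in the tolerance, its output has no more terms than a best approximation. If best $N$-term approximation converges with rate $s$, then under the usual assumption on the data its cost is $\mathcal O(\eps^{-1/s})$, without logarithmic factors. The admissible range of $s$ can be made arbitrarily large. The error is measured in a norm that dominates the energy norm, and neither the approximations nor their rate are affected by the pressure. There is no smallness condition. In three dimensions we assume that a strong solution exists.

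The proof has three ingredients. The first is a least squares formulation in a space that is scaling critical in three dimensions, but involves only $L_2$ and $H^1$ in the spatial direction. Hence no elliptic regularity is needed. The second is a basis of smooth divergence-free wavelets that retains its approximation order up to the boundary. We construct it here, since the bases in \cite{LR92,Ste11,Ste16} live on $\R^n$ or on hypercubes. The third, and decisive, ingredient is an algorithm for the convective term. It orders the coefficients of both factors by size, and multiplies only those pairs whose \emph{ranks} have a small product. This needs no structure of the index sets. It would cost logarithmic factors for a general bilinear map, but the convective term remains bounded when one of its arguments is measured in $\ell_{\mathfrak p}$ for some $\mathfrak p>2$, and this gain removes them.

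The result is one of asymptotic complexity. The constants depend on the viscosity, the final time and the size of the solution, and the wavelets use a large refinement factor. We do not approximate the pressure, and we report no experiments.

In Section~\ref{sec:ls} we introduce the least squares formulation and prove that it is well-posed. Section~\ref{sec:trial} contains the bases and a priori rates. In Section~\ref{sec:adapt} we describe the adaptive method and bound its cost.

\subsection{Notation}
We write $C\lesssim D$ if $C\le cD$ for a constant $c$ that does not depend on the functions, levels or tolerances involved, and $C\eqsim D$ if also $D\lesssim C$. The set of isomorphisms $E\to F$ is $\Lis(E,F)$. Scalar products and norms in $L_2(O)$ are written $(\cdot,\cdot)_O$ and $\|\cdot\|_O$, and we omit $O$ when it is the whole domain. For sequences, $\|\cdot\|$ is the $\ell_2$-norm. A \emph{spline} is a piecewise polynomial with respect to a finite partition into polytopes. An arithmetic operation, a comparison, and the access to a coefficient by its index each count as one operation.

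\subsection{Navier--Stokes problem with no-slip conditions}
Let $\Omega\subset\R^n$, $n\in\{2,3\}$, be a bounded connected Lipschitz polytope, $I:=(0,T)$ and $\nu>0$. Given $f$ and $u_0$, we seek the velocity $u$ in
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p&=f,\quad \divv u=0&&\text{in }I\times\Omega,\\
u&=0&&\text{on }I\times\partial\Omega,\\
u(0,\cdot)&=u_0&&\text{on }\Omega.
\end{aligned}\right.
\end{equation}

\section{Least squares formulation}\label{sec:ls}

\subsection{The solution space}
Let $H$ be the orthogonal complement of $\nabla H^1(\Omega)$ in $L_2(\Omega)^n$, and $V:=\{v\in H^1_0(\Omega)^n\colon\divv v=0\}$. With $A$ the Stokes operator, put $V_{1/2}:=[H,V]_{1/2}=D(A^{1/4})$. With $H^{-1/4}(I):=H^{1/4}(I)'$, we define
\begin{gather*}
X:=H^{1/4}(I;V)\cap H^{3/4}(I;H),\qquad Y:=H^{-1/4}(I;V)\cap H^{1/4}(I;H),
\end{gather*}
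the data space $\mathscr F:=Y'\times V_{1/2}$, and $X_0:=\{u\in X\colon u(0)=0\}$.

Expanding in the eigenfunctions of $A$, the component $\theta$ with eigenvalue $\Lambda$ contributes
\begin{equation}\label{modes}
\Lambda\|\theta\|_{H^{1/4}}^2+\|\theta\|_{H^{3/4}}^2\qquad\text{or}\qquad\Lambda\|\theta\|_{H^{-1/4}}^2+\|\theta\|_{H^{1/4}}^2
\end{equation}
to the squared norm of $X$ or $Y$. From $\|\theta\|_{L_\infty}^2\lesssim\|\theta\|_{H^{1/4}}\|\theta\|_{H^{3/4}}$, $\|\theta\|^2\le\|\theta\|_{H^{-1/4}}\|\theta\|_{H^{1/4}}$, and Sobolev's embedding, we get
\[
X\hookrightarrow C(\bar I;V_{1/2})\cap L_4(I;V),\qquad L_2(I;V_{1/2}')\hookrightarrow Y'.
\]
We set
\[
(Bu)(v):=\int_I(\partial_tu,v)+\nu(\nabla u,\nabla v)\,dt,\qquad C(w,u)(v):=\int_I(w\cdot\nabla u,v)\,dt,
\]
where the first integral is extended by continuity. Since $\partial_t$ maps $H^{3/4}(I)$ into $H^{-1/4}(I)$, the map $B\colon X\to Y'$ is bounded. From $V\hookrightarrow L_6(\Omega)^n$ and $V_{1/2}\hookrightarrow L_3(\Omega)^n$ we have
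\begin{equation}\label{conv}
\|w\cdot\nabla u\|_{V_{1/2}'}\lesssim\|w\|_V\|u\|_V ,
\end{equation}
so that $C\colon X\times X\to L_2(I;V_{1/2}')$ is bounded. For $(f,u_0)\in\mathscr F$, problem \eqref{NS} reads
\[
F(u):=\big(Bu+C(u,u)-f,\ u(0)-u_0\big)=0,\qquad F\colon X\to\mathscr F .
\]

\subsection{The linear problem}
The next result is a shifted variant of the fractional formulations in \cite{BB83,SS17}. We write $H^\sigma_{0,}(I)$ for the functions in $H^\sigma(I)$, $\sigma>\frac12$, that vanish at $0$.

\begin{proposition}\label{prop:stokes}
It holds that $u\mapsto(Bu,u(0))\in\Lis(X,\mathscr F)$.
\end{proposition}

\begin{proof}
Since $\|e^{-\nu\Lambda t}\|^2_{H^\sigma(I)}\lesssim\Lambda^{2\sigma-1}$, the map $u_0\mapsto e^{-\nu tA}u_0$ is bounded from $V_{1/2}$ into the kernel of $B$ in $X$. So it suffices to show $B\in\Lis(X_0,Y')$, which we do for each eigenvalue $\Lambda$ with uniform constants.

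The operator $D:=d/dt$ with domain $H^1_{0,}(I)$ is invertible and maximal accretive in $L_2(I)$. Hence the domain of $D^\sigma$ is $[L_2(I),H^1_{0,}(I)]_\sigma$ for $0\le\sigma\le1$, and $\|(D+c)^{1/2}x\|\eqsim\|D^{1/2}x\|+c^{1/2}\|x\|$ uniformly in $c>0$, see \cite[Ch.~4]{Lun18}. The analogous statements hold for $D^*$. Therefore
\[
\theta\mapsto(D+\nu\Lambda)^{1/2}D^{1/4}\theta,\qquad\tilde\theta\mapsto(D^*+\nu\Lambda)^{1/2}(D^*)^{-1/4}\tilde\theta
\]
are uniform isomorphisms onto $L_2(I)$ from $H^{3/4}_{0,}(I)$ and $H^{1/4}(I)$, equipped with the first and second norm in \eqref{modes}. The scalar product of the two images is $((D+\nu\Lambda)\theta,\tilde\theta)$.
\end{proof}

In particular, for $f\in L_2(I;V_{1/2}')$ and $u_0\in V_{1/2}$, which is the setting of Fujita and Kato \cite{FK64}, a weak solution of \eqref{NS} lies in $X$ if and only if it lies in $L_4(I;V)$. We call a solution in $X$ a \emph{strong solution}.

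\subsection{Well-posedness of the least squares problem}
The following lemma uses causality to dispense with a smallness condition.

\begin{lemma}\label{lem:volterra}
Let $u\in X$ satisfy $Bu=g+g_1$, where $g\in Y'$ and $\|g_1(t)\|_{V_{1/2}'}\le\zeta(t)\|u(t)\|_V$ for some $\zeta\in L_4(I)$. Then $\|u\|_X\lesssim\|(g,u(0))\|_{\mathscr F}$, with a constant that depends on $\zeta$ only through an upper bound for $\|\zeta\|_{L_4(I)}$.
\end{lemma}

\begin{proof}
Let $z\in X$ solve $Bz=g$, $z(0)=u(0)$. By Duhamel's formula, $u-z$ on $(0,t)$ depends only on $g_1|_{(0,t)}$. So by Proposition~\ref{prop:stokes}, $U(t):=\|u\|_{L_4(0,t;V)}$ satisfies
\[
U(t)\le\|z\|_{L_4(I;V)}+c_0\big\|\zeta\|u\|_V\big\|_{L_2(0,t)} .
\]
Split $I$ into at most $1+(2c_0\|\zeta\|_{L_4})^4$ intervals $(t_{i-1},t_i)$ on which the $L_4$-norm of $\zeta$ is at most $1/(2c_0)$. Then $\frac12U(t_i)\le\|z\|_{L_4(I;V)}+c_0\|\zeta\|_{L_4}U(t_{i-1})$. Thus $U(T)\lesssim\|z\|_X$, so that $\|g_1\|_{Y'}\lesssim\|z\|_X$, and Proposition~\ref{prop:stokes} gives the claim.
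\end{proof}

\begin{theorem}\label{thm:wp}
For every $w\in X$ we have $DF(w)\in\Lis(X,\mathscr F)$, and the norms of $DF(w)$ and its inverse are bounded on bounded sets. For $u,v$ in a bounded subset of $X$,
\begin{equation}\label{apost}
\|F(v)-F(u)\|_{\mathscr F}\eqsim\|v-u\|_X .
\end{equation}
In particular, $F$ has at most one zero. For $n=2$ it has a zero, and $\|v\|_X$ is bounded in terms of $\|F(v)\|_{\mathscr F}+\|(f,u_0)\|_{\mathscr F}$.
\end{theorem}

\begin{proof}
We have $DF(w)u=(Bu+C(w,u)+C(u,w),u(0))$. By \eqref{conv}, Lemma~\ref{lem:volterra} applies with $\zeta\eqsim\|w\|_V$ and bounds $DF(w)$ from below. The method of continuity along the segment from $0$ to $w$ gives surjectivity. Since $F$ is quadratic,
\begin{equation}\label{quad}
F(v)-F(u)=DF\big(\tfrac{u+v}2\big)(v-u),
\end{equation}
which yields \eqref{apost}.

Let $n=2$ and $Bv+C(v,v)=g$. Let $z\in X$ solve $Bz=g$, $z(0)=v(0)$. Then $y:=v-z$ lies in $L_2(I;V)\cap H^1(I;V')$ and $y(0)=0$. From $(v\cdot\nabla y,y)=0$ and Ladyzhenskaya's inequality,
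\[
\tfrac12\tfrac{d}{dt}\|y\|^2+\nu\|\nabla y\|^2=(v\cdot\nabla y,z)\le\tfrac\nu2\|\nabla y\|^2+c\|z\|_{L_4(\Omega)}^4(1+\|y\|^2).
\]
Gronwall's lemma bounds $y$, and hence $v$, in $L_4(I\times\Omega)^2$ in terms of $\|z\|_X$. Since now $V_{1/2}\hookrightarrow L_4(\Omega)^2$, Lemma~\ref{lem:volterra} with $\zeta\eqsim\|v\|_{L_4(\Omega)}$ gives the bound on $\|v\|_X$. The range of $F$ is open by the inverse function theorem, and closed by this bound and \eqref{apost}. So it equals $\mathscr F$.
\end{proof}

\begin{remark}
By \eqref{apost}, on a bounded set that contains the solution, the residual is a reliable and efficient error estimator. Its minimizers over any subset are quasi-best approximations from that subset.
\end{remark}

\section{Trial spaces}\label{sec:trial}
We fix the largest rate $\bar s>0$ that we aim for, an integer $m\ge12\bar s+16$, and $r:=m+3$. We first construct a local basis for the polynomial moments of divergence-free fields, and then lift these moments to smooth fields.

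\subsection{Moments of divergence-free fields}
Let $\cT$ be the edgewise subdivision with factor $k$ of a fixed conforming partition of $\Omega$ into simplices \cite{EG00}, and $h:=1/k$. Up to scaling and translation, the patches with a bounded number of layers have finitely many shapes, independently of $k$. For $K\in\cT$, let $\omega_K$ be the patch of two layers of elements around $K$. Let $\Gamma_K$ be the union of the $(n-1)$-faces of these elements that lie in $\partial\Omega$. Since $\Omega$ is Lipschitz, any two elements that contain a given point are joined by a chain of such elements in which neighbours share an $(n-1)$-face.

Let $\mathcal D$ be the space of discontinuous piecewise polynomial vector fields of degree $m$, and $Q$ the $L_2$-orthogonal projector onto it. Let $S$ be the Lagrange finite element space of degree $m+1$ without boundary conditions, with equispaced nodes $\xi$ and nodal basis $q_\xi$. For each $\xi$ we select an element $K(\xi)\ni\xi$. Since $\nabla S\subset\mathcal D$,
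\[
QH\subset Z:=\{z\in\mathcal D\colon(z,\nabla q)=0\ \ (q\in S)\}.
\]

Let $M\ge2$ be an integer, to be chosen in Theorem~\ref{thm:riesz}. An index $j\ge0$ refers to $k=M^j$, so that the partitions $\cT_j$ are nested and $h_j=M^{-j}$. We put $W_0:=Z_0$ and $W_j:=\{z\in Z_j\colon Q_{j-1}z=0\}$ for $j\ge1$.

\begin{lemma}\label{lem:W}
Each $W_j$ has a basis $\{w_\mu\}$ of normalized functions with supports of diameter $\lesssim h_j$ and bounded overlap. The coefficient of $w_\mu$ in $z\in W_j$ is $\lesssim\|z\|_K$ for some $K\in\cT_{j-1}$ in $\supp w_\mu$ (with $K=\Omega$ for $j=0$). The constants may depend on $M$.
\end{lemma}

\begin{proof}
Let $j\ge1$. For $K\in\cT_{j-1}$, let $\mathcal D_K$ consist of the $z\in\mathcal D_j$ that are supported in $K$ and orthogonal to $P_m(K)^n$. Call a node of $S_j$ new if it is not a node of $S_{j-1}$. Then $S_j$ is spanned by $S_{j-1}$ and the $q_\xi$ with $\xi$ new. So $W_j$ consists of the $z\in\bigoplus_K\mathcal D_K$ with $(z,\nabla q_\xi)=0$ for all new $\xi$.

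The functionals $(\cdot,\nabla q_\xi)_K$ for the new $\xi\in K$ are linearly independent on $\mathcal D_K$. Indeed, if a combination $q$ of these $q_\xi$ has $\nabla q\perp\mathcal D_K$, then $q|_K\in P_{m+1}(K)$, and it vanishes at all nodes of $S_{j-1}$ in $K$. Take functions $z_{K,\xi}\in\mathcal D_K$ dual to these functionals, and a basis of their joint kernel in $\mathcal D_K$. For each new $\xi$ fix one $K_\xi\in\cT_{j-1}$ that contains it. The kernel bases, together with the $z_{K,\xi}-z_{K_\xi,\xi}$ for $K\ni\xi$, $K\ne K_\xi$, form a basis of $W_j$. The bounds follow because there are finitely many shapes.
\end{proof}

\subsection{A smooth lifting}
In this subsection all constants are independent of $k$. Let $b_a$ be the piecewise linear hat function of a vertex $a$, and let
\[
K^*:=\{x\in K\colon b_a(x)\ge\tfrac1{2n+2}\text{ for all vertices }a\text{ of }K\}.
\]

\begin{lemma}\label{lem:local}
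Let $O$ be the interior of an element, or of the union of two elements with a common $(n-1)$-face. Let $y\in\mathcal D|_O$, and let $g$ be a $C^r$-spline supported in the corresponding sets $K^*$, with
\[
(y,\nabla q)_O+(g,q)_O=0\qquad(q\in S).
\]
Then there is a spline $v\in C^r_c(O)^n$, depending linearly on $(y,g)$, with $\divv v=g$ and $Qv=y$. After scaling to $h=1$ we have $\|v\|_{C^r}\lesssim\|y\|_O+\|g\|_{C^r}$. The degree and the number of pieces of $v$ are bounded in terms of those of $g$.
\end{lemma}

\begin{proof}
Taking $q=1$ shows $\int g=0$. With a fixed chain of overlapping cubes in $O$, a spline partition of unity, and spline bumps in the overlaps, we split $g$ into parts with mean zero that are each supported in one cube. For such a part $g^{(0)}$, take univariate spline bumps $\eta_i$ with integral one, and put
\[
g^{(i)}:=\eta_1(x_1)\cdots\eta_i(x_i)\int g^{(0)}\,dx_1\cdots dx_i .
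\]
Then $g^{(n)}=0$. The field with components $\int_{-\infty}^{x_i}(g^{(i-1)}-g^{(i)})\,dx_i$ is a $C^r$-spline, is supported in the cube, and has divergence $g^{(0)}$. Let $v'$ be the sum of these fields. Then $y-Qv'\perp\nabla S|_O$.

Consider the divergence-free fields $(\partial_j\chi)e_i-(\partial_i\chi)e_j$ for splines $\chi\in C_c^{r+1}(O)$. An element of $\mathcal D|_O$ orthogonal to all of them is curl-free. Since $O$ is simply connected, it lies in $\nabla S|_O$. Hence the images under $Q$ of finitely many such fields span the orthogonal complement of $\nabla S|_O$ in $\mathcal D|_O$. Adding a combination of them to $v'$ gives $v$.
\end{proof}

\begin{proposition}\label{prop:E}
There is a linear map $E\colon\mathcal D\to H^1_0(\Omega)^n\cap C^r(\bar\Omega)^n$ with the following properties.
\begin{enumerate}
\item[(a)] $QE=\Id$ and $EZ\subset V$.
\item[(b)] $(Ez)|_K$ depends only on $z|_{\omega_K}$. It is a spline of bounded degree with a bounded number of pieces, and $|Ez|_{W^i_\infty(K)}\lesssim h^{-i-n/2}\|z\|_{\omega_K}$ for $i\le r$.
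\item[(c)] If $\pi\in P_m^n$ is divergence-free and vanishes on $\Gamma_K$, and $z=\pi$ on $\omega_K$, then $Ez=\pi$ on $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the tensor product $C^{r+1}$ B-splines on a grid of width $ch$ whose supports meet $\bar\Omega$. For $c$ small enough, each of them can be assigned to a vertex $a$ such that $b_a\ge\frac1{2n+2}$ on the part of its support in $\bar\Omega$. Let $\chi_a$ be the sum of those assigned to $a$. Then $\sum_a\chi_a=1$ near $\bar\Omega$. The map $\varphi(x):=\sum_a\chi_a(x)a$ sends each closed simplex of $\cT$, of any dimension, into itself.

We identify vector fields with $(n-1)$-forms, so that $d$ corresponds to $\divv$. Let $J$ be Poincar\'e's homotopy operator for $\varphi_t:=\varphi+t(\Id-\varphi)$, that is,
\[
(J\pi)(x)(e_1,\dots,e_{n-2}):=\int_0^1\pi(\varphi_t(x))\big(x-\varphi(x),D\varphi_t(x)e_1,\dots,D\varphi_t(x)e_{n-2}\big)\,dt .
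\]
For a divergence-free polynomial $\pi$, the form $J\pi$ is a $C^r$-spline, and $dJ\pi=\pi-\varphi^*\pi$.

Given $z\in\mathcal D$, let $\pi_a$ be its $L_2$-projection, on the elements that contain $a$, onto the divergence-free fields in $P_m^n$ that vanish on all boundary faces containing $a$. Put
\[
v_0:=\sum_a\big(\chi_a\pi_a+d\chi_a\wedge J\pi_a\big).
\]
If $x\in\supp\chi_a$ lies in a boundary face, then $a$ and the segment from $x$ to $\varphi(x)$ lie in that face. So $\pi_a(x)=0$ and $J\pi_a(x)=0$, and thus $v_0=0$ on $\partial\Omega$. Moreover,
\[
dv_0=\sum_ad\chi_a\wedge(\pi_a-dJ\pi_a)=\sum_ad\chi_a\wedge\varphi^*\pi_a .
\]
Near a point of $K\setminus K^*$, the map $\varphi$ takes values in an $(n-1)$-face, and $\chi_a=b_a\circ\varphi$. There $dv_0$ is the pullback of an $n$-form on that face, and so it vanishes. Hence $g:=-\divv v_0$ is a $C^r$-spline supported in $\bigcup_KK^*$.

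We correct the divergence and the moments as in flux equilibration, cf.~\cite{BS08}. Put $y:=z-Qv_0$ and $c_{K,\xi}:=(y,\nabla q_\xi)_K+(g,q_\xi)_K$. Integration by parts shows $\sum_{K\ni\xi}c_{K,\xi}=(z,\nabla q_\xi)$. Let $g_{K,\xi}$, $\xi\in K$, be $C^r$-splines supported in $K^*$ and dual to the $q_\xi|_K$. Lemma~\ref{lem:local} gives $v_K$, supported in $K$, with
\[
Qv_K=y|_K,\qquad\divv v_K=g|_K-\sum_{\xi\in K}c_{K,\xi}\,g_{K,\xi}.
\]
Applied along a chain from $K$ to $K(\xi)$, it also gives $v_{K,\xi}$, supported in the elements containing $\xi$, with $Qv_{K,\xi}=0$ and $\divv v_{K,\xi}=g_{K,\xi}-g_{K(\xi),\xi}$. We define
\[
Ez:=v_0+\sum_Kv_K+\sum_K\sum_{\xi\in K}c_{K,\xi}\,v_{K,\xi}.
\]
Then $QEz=z$ and $\divv Ez=-\sum_\xi(z,\nabla q_\xi)\,g_{K(\xi),\xi}$, which is (a). Property (b) follows from the construction by scaling. In the situation of (c), we have $\pi_a=\pi$ for all vertices of the elements that touch $K$. On these elements $v_0=\pi$, $y=0$ and $g=0$, so that $Ez=\pi$ on $K$.
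\end{proof}

Let $P:=EQ$ and $\osc_K(v):=\inf_{\pi\in P_m^n}|v-\pi|_{H^1(\omega_K)}$. If $v\in H^1(\omega_K)^n$ is divergence-free and vanishes on $\Gamma_K$, then
\begin{equation}\label{jackson}
\|v-Pv\|_K\lesssim h\osc_K(v)\lesssim h^d|v|_{H^d(\omega_K)}\qquad(1\le d\le m+1).
\end{equation}
To see this, take a minimizing $\pi$ for which $v-\pi$ has mean zero on $\omega_K$. By equivalence of norms in finite dimensions, the $L_2(\omega_K)$-distance from $\pi$ to the polynomials in (c) is at most a multiple of
\[
h\|\divv(\pi-v)\|_{\omega_K}+h^{1/2}\|\pi-v\|_{\Gamma_K}\lesssim h\osc_K(v).
\]
Now use (b), (c), and the inequalities of Poincar\'e and Bramble--Hilbert.

\subsection{Wavelets in space and in time}
For a basis function $w_\mu$ of $W_j$ we set $\psi_\mu:=E_jw_\mu$ and $h_\mu:=h_j$. These are divergence-free $C^r$-splines in $V$. Their supports have diameter $\lesssim h_\mu$, and
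\begin{equation}\label{wav}
|\psi_\mu|_{W^i_\infty(\Omega)}\lesssim h_\mu^{-i-n/2}\quad(i\le r),\qquad Q_{j-1}\psi_\mu=0\quad(j\ge1).
\end{equation}
To analyze them, we use the maps
\[
\cS w:=\sum_jE_jw_j,\qquad\cA v:=(\cA_jv)_{j\ge0},\qquad\cA_j:=Q_j(\Id-P_{j-1}),\quad P_{-1}:=0,
\]
where $w=(w_j)$ with $w_j\in W_j$. By Proposition~\ref{prop:E}(a), $\cA_jH\subset W_j$. We put
\[
\|w\|_{\sigma,\kappa}^\kappa:=\sum_j\sum_{K\in\cT_j}\big(h_j^{-\sigma}\|w_j\|_K\big)^\kappa\qquad\big(-1\le\sigma\le\bar s+2,\ \ \tfrac12\le\tfrac1\kappa\le\bar s+\tfrac12\big).
\]
By Lemma~\ref{lem:W}, for $w=\sum c_\mu w_\mu$ this is equivalent to the $\ell_\kappa$-norm of $(h_\mu^{-\sigma}c_\mu)$. The next proof combines the usual direct and inverse estimates \cite{Dah96} with a Neumann series, which replaces nestedness of the spaces $E_jZ_j$.

\begin{theorem}\label{thm:riesz}
For $M$ sufficiently large, $\{\psi_\mu\}$ is a Riesz basis for $H$, and $\{h_\mu\psi_\mu\}$ is a Riesz basis for $V$. For $v=\sum c_\mu\psi_\mu\in H$,
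\begin{equation}\label{coef}
\|(h_\mu^{-\sigma}c_\mu)\|_{\ell_\kappa}\lesssim\|\cA v\|_{\sigma,\kappa}.
\end{equation}
\end{theorem}

\begin{proof}
We have $\cA_jE_iw_i=0$ for $i>j$, because then $Q_jw_i=0$. Likewise $\cA_jE_jw_j=w_j$. Also $\cA_jE_{j-1}=0$, because $P_{j-1}E_{j-1}=E_{j-1}$. Hence
\[
\cA\cS=\Id+\cR,\qquad(\cR w)_j=\sum_{i\le j-2}\cA_jE_iw_i .
\]
Let $l:=j-i\ge2$, and let $K\in\cT_j$ lie in $K'\in\cT_i$. By \eqref{jackson} on $\cT_{j-1}$ with $d=m+1$, and Proposition~\ref{prop:E}(b) on $\cT_i$,
\[
\|\cA_jE_iw_i\|_K\le c\,M^{-(l-1)(m+1)}\|w_i\|_{O'},
\]
where $O'$ is the patch of four layers around $K'$, and $c$ is independent of $M$. Each $K'$ contains $M^{nl}$ elements $K$, and $\sigma+n/\kappa\le m/2$. So the part of $\cR$ with $j-i=l$ has quasi-norm at most
\[
c'M^{l(\sigma+n/\kappa)-(l-1)(m+1)}\le c'M^{-(l-1)},
\]
with $c'$ independent of $M$. We fix $M$ so large that the Neumann series for $(\Id+\cR)^{-1}$ converges for all admissible $(\sigma,\kappa)$. From here on, constants may depend on $M$.

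By \eqref{wav}, $\|E_jw_j\|_{H^2(\Omega)}\lesssim h_j^{-2}\|w_j\|$ and $\|E_jw_j\|_{H^1(\Omega)'}\lesssim h_j\|w_j\|$. Real interpolation \cite[Ch.~3 and \S5.6]{BL76} gives
\begin{equation}\label{synth}
\|\cS w\|_{H^\sigma(\Omega)}\lesssim\|w\|_{\sigma,2}\qquad(-1<\sigma<2),
\end{equation}
where negative orders denote dual spaces.

Next we bound $\cA$. From $\cA_j=\cA_jQ_j$ and the inverse inequality on $\mathcal D_j$, we get $\|\cA_jv\|\lesssim h_j^{-1/3}\|v\|_{H^{-1/3}(\R^n)}$. If $\Gamma_K=\emptyset$, then $P_j$ reproduces constants on $K$, and $\|v-P_jv\|_K\lesssim h_j^{1/3}|v|_{H^{1/3}(\omega_K)}$. For the other $K$ we use $\|v-P_jv\|_K\lesssim\|v\|_{\omega_K}$, where $\omega_K$ lies in a boundary strip $\Sigma_j$ of width $\lesssim h_j$. Hardy's inequality gives $\|v\|_{\Sigma_j}\lesssim h_j^{1/3}\|v\|_{H^{1/3}(\R^n)}$. By interpolation,
\begin{equation}\label{anal}
\|\cA v\|_{\sigma,2}\lesssim\|v\|_{H^\sigma(\R^n)}\qquad(|\sigma|<\tfrac13).
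\end{equation}
Now let $v\in V$, extended by zero. The elements with $\Gamma_K\ne\emptyset$ contribute to $\sum_jh_j^{-2}\|v-P_jv\|^2$ at most a multiple of
\[
\sum_jh_j^{-2}\|v\|^2_{\Sigma_j}\lesssim\|v/\operatorname{dist}(\cdot,\partial\Omega)\|^2\lesssim\|v\|_V^2 .
\]
On the union of the other elements, $\Id-P_j$ is bounded on $L_2(\R^n)^n$. By \eqref{jackson} it has norm $\lesssim h_j^2$ on the divergence-free fields in $H^2(\R^n)^n$. The divergence-free subspaces on $\R^n$ form an interpolation scale, so these elements also contribute $\lesssim\|v\|_V^2$. Hence $\|\cA v\|_{1,2}\lesssim\|v\|_V$.

If $\cA v=0$, then by induction $Q_jv=0$ for all $j$, and so $v=0$. Thus $\cA$ is a bounded injection of $H$ or $V$ into the sequence space with $\sigma=0$ or $\sigma=1$. It is onto because $\cA\cS$ is. Therefore $\cS=\cA^{-1}(\Id+\cR)$ is an isomorphism, and $\cS^{-1}=(\Id+\cR)^{-1}\cA$ gives \eqref{coef}.
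\end{proof}

The same construction, in simpler form, gives temporal wavelets $\theta_\lambda$. We use the uniform partitions of $I$ into $M^\ell$ intervals, write $\tau_\lambda:=M^{-\ell}$, and drop the divergence constraint. Then $W_\ell$ is Alpert's space $\mathcal D_\ell\ominus\mathcal D_{\ell-1}$ \cite{Alp93}. The lifting is $\sum_a\chi_a\pi_a$, with $\pi_a$ required to vanish at $0$ if $a=0$, plus spline bumps in each interval that restore the moments. The proof above applies with $L_2(I)$ and $H^1_{0,}(I)$ in place of $H$ and $V$, where functions are extended by zero at $0$ and by reflection at $T$. We take $M$ large enough for both constructions.

So $\theta_\lambda(0)=0$, and the analogues of \eqref{wav} and \eqref{coef} hold. By interpolation, $\{\tau_\lambda^\sigma\theta_\lambda\}$ is a Riesz basis for $H^{1/4}(I)$ if $\sigma=\frac14$, and for $H^{3/4}_{0,}(I)$ if $\sigma=\frac34$. By \eqref{synth}, \eqref{anal} and the invertibility of $\Id+\cR$, it is a Riesz basis for $H^{-1/4}(I)$ if $\sigma=-\frac14$.

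\subsection{Space-time bases, and a priori rates}
To a product with scales $(\tau,h)$ we attach
\[
\alpha:=\tau^{-1/2},\qquad\beta:=h^{-1},\qquad\omega:=\max(\alpha,\beta).
\]
With $\tilde\theta_\lambda(t):=\theta_\lambda(T-t)$, the collections
\[
\{\alpha^{-1/2}\omega^{-1}\,\theta_\lambda\otimes\psi_\mu\}\qquad\text{and}\qquad\{\alpha^{1/2}\omega^{-1}\,\tilde\theta_\lambda\otimes\psi_\mu\}
\]
are Riesz bases for $X_0$ and $Y$. Indeed, each of these spaces is the intersection of two tensor product spaces, both of which have norms that are diagonal in the wavelet coefficients up to equivalence.

For the initial values, fix a $C^r$-spline $\eta$ on $[0,\infty)$ with $\eta(0)=1$ and support in $[0,1]$. Put $\eta_\mu(t):=\eta(t/(Th_\mu^2))$. We add to the first collection the \emph{initial functions} $h_\mu^{1/2}\eta_\mu\otimes\psi_\mu$. They have the same form as the other trial functions, with $\tau=h_\mu^2$ and temporal factor $h_\mu^{-1}\eta_\mu$, except that this factor has no vanishing moments. Their traces $h_\mu^{1/2}\psi_\mu$ form a Riesz basis for $V_{1/2}$. By $\|\eta_\mu\|^2_{H^\sigma(I)}\lesssim h_\mu^{2-4\sigma}$ and Theorem~\ref{thm:riesz}, they define a bounded right inverse of the trace map $X\to V_{1/2}$. So the enlarged collection is a Riesz basis for $X$.

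We denote coefficient vectors by boldface letters. Let $e_N(\bb u)$ be the $\ell_2$-distance from $\bb u$ to the vectors with at most $N$ nonzero entries, and
\[
\|\bb u\|_{\mathscr A^s}:=\sup_{N\ge0}(N+1)^se_N(\bb u).
\]
Recall that $\ell_\kappa\hookrightarrow\mathscr A^s$ for $1/\kappa=s+\frac12$. For $n=2$, let $\mathfrak r$ be the distance to the corners of $\Omega$. For a fixed small $\delta_0>0$, let $\mathcal K^d$ be the Kondratiev space with squared norm $\sum_{i\le d}\|\mathfrak r^{i-1-\delta_0}\nabla^iv\|^2$.

\begin{proposition}\label{prop:rate}
Let $d\le m+1$ be an integer, and $0<s\le\bar s$ with $s<\frac{d-1}n$. Let $\mathcal Z:=V\cap H^d(\Omega)^n$ or, if $n=2$, $\mathcal Z:=V\cap\mathcal K^d$. Then $\|\bb u\|_{\mathscr A^s}\lesssim\|u\|_{H^d(I;\mathcal Z)}$.
\end{proposition}

\begin{proof}
Let $1/\kappa=s+\frac12$. For $v\in H^d(\Omega)^n$, H\"older's inequality bounds the $\ell_\kappa$-norm of $(\osc_K(v))_{K\in\cT_j}$ by a multiple of $h_j^{d-1-ns}|v|_{H^d}$. Let $v\in\mathcal K^d$. The $\mathcal O(M^{2(j-i)})$ elements whose patches have distance $\eqsim M^{-i}$ to the corners, $0\le i\le j$, contribute $\lesssim M^{-(j-i)(d-1-2s)-i\delta_0}\|v\|_{\mathcal K^d}$ to this norm. The remaining $\mathcal O(1)$ elements contribute $\lesssim h_j^{\delta_0}\|v\|_{\mathcal K^d}$. In both cases \eqref{jackson} and \eqref{coef} give
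\begin{equation}\label{spatial}
\|(h_\mu^{-1}c_\mu)\|_{\ell_\kappa}\lesssim\|v\|_{\mathcal Z}\qquad\big(v=\textstyle\sum c_\mu\psi_\mu\in\mathcal Z\big).
\end{equation}

Write $u-u(0)=\sum_\lambda\theta_\lambda\otimes u_\lambda$, and note that $s+1<d$. The temporal versions of \eqref{jackson} and \eqref{coef}, tensorized with the Hilbert space $\mathcal Z$, give $\sum_\lambda\tau_\lambda^{-2(s+1)}\|u_\lambda\|_{\mathcal Z}^2\lesssim\|u\|^2_{H^d(I;\mathcal Z)}$. By H\"older's inequality on each level, $(\tau_\lambda^{-3/4}\|u_\lambda\|_{\mathcal Z})\in\ell_\kappa$. Since $\alpha^{1/2}\omega\le\tau^{-3/4}h^{-1}$, \eqref{spatial} shows that $u-u(0)$ has coefficients in $\ell_\kappa$.

By \eqref{spatial} for $u(0)$, it remains to show that the coefficients of $1\otimes\psi_\mu$ have $\ell_\kappa$-norm $\lesssim h_\mu^{-1}$. The coefficient of the initial function is $h_\mu^{-1/2}$. On a temporal level with $\tau\ge h_\mu^2$, the function $\cA_\ell(1-\eta_\mu)$ lives on $\mathcal O(1)$ intervals, with norms $\lesssim\tau^{1/2}$. On a finer level it lives on $\mathcal O(h_\mu^2/\tau)$ intervals, with norms $\lesssim\tau^{1/2}(\tau/h_\mu^2)^{m+1}$. Hence $\|\cA(1-\eta_\mu)\|_{1/4,\kappa}\lesssim1$ and $\|\cA(1-\eta_\mu)\|_{3/4,\kappa}\lesssim h_\mu^{-1/2}$. Now use \eqref{coef} and $\alpha^{1/2}\omega\le\tau^{-1/4}h^{-1}+\tau^{-3/4}$.
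\end{proof}

Here $\frac{d-1}n$ is the rate of approximation of order $d$ in $H^1(\Omega)$ alone. Quasi-uniform space-time partitions give $\frac{d-1}{n+1}$, which is $\frac13$ in the setting of \cite{GS22}. The next corollary shows that corners do not limit the rate.

\begin{corollary}\label{cor:polygon}
Let $n=2$ and $u_0=0$, and let $f\in C^\infty(\bar I\times\bar\Omega)^2$ vanish near $t=0$. Then the solution of \eqref{NS} satisfies $\bb u\in\mathscr A^{\bar s}$.
\end{corollary}

\begin{proof}
Extend $f$ smoothly in time. By Theorem~\ref{thm:wp}, the solution depends smoothly on the data. Applying this to small time translates of $f$ gives $\partial_t^iu\in X$ for all $i$, and so $u\in C^\infty(\bar I;V)$.

At each time, $u$ solves the stationary Stokes problem with right-hand side $g:=f-\partial_tu-\divv(u\otimes u)$. On a polygon, its solution operator maps $H^{-2/3}(\Omega)^2$ into $H^{4/3}(\Omega)^2$. For small $\delta_0$ and all $d\ge2$ it also satisfies $\|u\|_{\mathcal K^d}\lesssim\sum_{i\le d-2}\|\mathfrak r^{i+1-\delta_0}\nabla^ig\|$. See \cite{Dau89,KMR01} for both results.

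Since $g\in C^\infty(\bar I;L_{3/2})$, the first result gives $u\in C^\infty(\bar I;L_\infty)$. Hence $g\in C^\infty(\bar I;L_2)$ and $u\in C^\infty(\bar I;\mathcal K^2)$. For $d\ge2$ the space $\mathcal K^d$ is closed under products, as one sees by scaling on dyadic annuli. By induction, $u\in C^\infty(\bar I;\mathcal K^d)$ for all $d$, and Proposition~\ref{prop:rate} applies.
\end{proof}

\section{Adaptive solution}\label{sec:adapt}
We test the first component of $F$ with the basis for $Y$, and expand the second in the basis $\{h_\mu^{1/2}\psi_\mu\}$. This gives a map on $\ell_2$,
\[
\bb F(\bb v)=\bb B\bb v+\bb C(\bb v,\bb v)-\bb d,
\]
to which Theorem~\ref{thm:wp} applies. The rows of $\bb B$ that belong to the initial condition merely select the coefficients of the initial functions, and $\bb C$ vanishes in these rows. We regard $\bb C$ also as a trilinear form. Every entry of $\bb B$ or $\bb C$ is an integral of a product of splines with a bounded number of pieces, so it can be computed exactly in $\mathcal O(1)$ operations.

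\subsection{Compression}
Apart from the rows just mentioned, an entry of $\bb B$ belongs to a trial and a test function. An entry of $\bb C$ belongs to two trial functions and a test function. We number these slots, with the test function last. The entry vanishes unless the supports overlap.

For such a tuple, let $\rho_t$ be the ratio of the largest to the smallest temporal scale. Let $\gamma_t$ be the ratio of the second smallest to the smallest one, except that $\gamma_t:=1$ if the smallest is attained by an initial function. Define $\rho_x$ and $\gamma_x$ likewise from the spatial scales, without this exception. Put $\rho:=\rho_t\rho_x$ and $\gamma:=\gamma_t\gamma_x^n$.

\begin{lemma}\label{lem:entry}
Each of these entries of $\bb B$ and $\bb C$ is $\lesssim\gamma^{-(m-1)/n}\rho^{-1/4}$ in modulus.
\end{lemma}

\begin{proof}
An entry is made up of temporal and spatial integrals. If $\gamma_t>1$ or $\gamma_x>1$, then the finest factor in the corresponding integral is a wavelet that is orthogonal to $P_m$ on each element of the preceding level. We move derivatives off this factor by integration by parts. No boundary terms arise, because $\theta_\lambda(0)=\tilde\theta_\lambda(T)=0$ and $\psi_\mu\in V$. In the convective term we use $(\psi_1\cdot\nabla\psi_2,\psi_3)=-(\psi_1\cdot\nabla\psi_3,\psi_2)$. Taylor expansion of the other factors then gains $\gamma_t^{-m-1}$ or $\gamma_x^{-m-1}$.

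For $\bb B$, this gives
\begin{align*}
|(\theta_1,\theta_2)|+(\alpha_1\alpha_2)^{-1}|(\theta_1',\theta_2)|&\lesssim\gamma_t^{-m-1},\\
|(\psi_1,\psi_2)|+(\beta_1\beta_2)^{-1}|(\nabla\psi_1,\nabla\psi_2)|&\lesssim\gamma_x^{-m-1}.
\end{align*}
The normalizing factor is $(\alpha_2/\alpha_1)^{1/2}/(\omega_1\omega_2)\le\gamma_t^{1/4}/(\omega_1\omega_2)$. So the entry is $\lesssim(\gamma_t\gamma_x)^{-m}$. This suffices unless the trial function is an initial function with $\alpha_1\ge\alpha_2$, because otherwise $\rho=\gamma_t\gamma_x$. In that case $\alpha_1=\beta_1$, and we use $|(\theta_1,\theta_2)|\lesssim\rho_t^{-1/2}$ and $|(\theta_1',\theta_2)|\lesssim\alpha_1\alpha_2=\beta_1^2\rho_t^{-1/2}$. The normalizing factor is at most $1/(\beta_1\beta_2)$, so the entry is $\lesssim\rho_t^{-1/2}\gamma_x^{-m}$.

For $\bb C$, let the subscripts $(1),(2),(3)$ denote increasing rearrangement, separately for $\alpha$, $\beta$ and $\omega$. Estimating the finest factor in $L_1$ and the others in $L_\infty$, we find
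\[
\Big|\int_I\theta_1\theta_2\theta_3\,dt\Big|\lesssim\alpha_{(1)}\gamma_t^{-m-1},\qquad|(\psi_1\cdot\nabla\psi_2,\psi_3)|\lesssim\beta_{(1)}^{3/2}\beta_{(2)}\gamma_x^{-m-1},
\]
where we used $n\le3$. The normalizing factor is $(\alpha_3/(\alpha_1\alpha_2))^{1/2}/(\omega_1\omega_2\omega_3)$. The test function is never an initial function, so $\alpha_3/(\alpha_1\alpha_2)\le\gamma_t^{1/2}/\alpha_{(1)}$. Moreover $\beta_{(1)}\le\omega_{(1)}$, $\beta_{(2)}\le\omega_{(2)}$ and $(\alpha_{(3)}\beta_{(3)})^{1/2}\le\omega_{(3)}$. Hence the entry is at most a multiple of
\[
(\gamma_t\gamma_x)^{-m}\,\frac{\alpha_{(1)}^{1/2}\beta_{(1)}^{3/2}\beta_{(2)}}{\omega_{(1)}\omega_{(2)}\omega_{(3)}}\le(\gamma_t\gamma_x)^{-m}\Big(\frac{\alpha_{(1)}\beta_{(1)}}{\alpha_{(3)}\beta_{(3)}}\Big)^{1/2}=(\gamma_t\gamma_x)^{-m}\rho_t^{-1/4}\rho_x^{-1/2}.\qedhere
\]
\end{proof}

Let $s^*:=\bar s+1$ and $\mathfrak p:=96/47$. For a trilinear form, let $|\!|\!|\cdot|\!|\!|$ be the largest of its three norms with one argument in $\ell_{\mathfrak p}$ and the other two in $\ell_2$. Since $\mathfrak p>2$, this is stronger than the usual norm. The gain below is in the spirit of the refined Sobolev inequalities in \cite{GMO97}.

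\begin{proposition}\label{prop:compress}
It holds that $|\!|\!|\bb C|\!|\!|<\infty$. For each integer $q\ge0$ there are $\bb B_q$ and $\bb C_q$ with
\[
\|\bb B-\bb B_q\|+|\!|\!|\bb C-\bb C_q|\!|\!|\lesssim2^{-s^*q}.
\]
When all indices but one are fixed, $\bb B_q$ and $\bb C_q$ have $\mathcal O(2^{q/2})$ nonzero entries, which can be found and computed in $\mathcal O(2^{q/2})$ operations.
\end{proposition}

\begin{proof}
We group the overlapping triples into classes. A class is fixed by the differences between the temporal levels, the differences between the spatial levels, and the slots that hold initial functions. Then $\gamma$ and $\rho$ are constant on a class, and the sum of $\rho^{-1/16}$ over all classes is finite.

Within a class, any two indices have $\lesssim\gamma$ completions to a triple. Indeed, in each variable the free factor has $\mathcal O(1)$ possible positions, unless it is strictly the finest. In that case it has $\lesssim\gamma_t$ or $\lesssim\gamma_x^n$ positions. Here we use that the temporal factor of an initial function is determined by its level.

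Label one slot as coarsest in time and one as coarsest in space. At least one slot, say $i$, carries neither label. In each variable it is among the two finest, so an index in slot $i$ also occurs in $\lesssim\gamma$ triples of the class. With $i',i''$ the other slots, and sums running over the class,
\[
\sum|x^{(1)}x^{(2)}x^{(3)}|\le\Big(\sum|x^{(i)}|^2\Big)^{\frac12}\Big(\sum|x^{(i')}x^{(i'')}|^2\Big)^{\frac12}\lesssim\gamma\,\|\bb x^{(1)}\|\|\bb x^{(2)}\|\|\bb x^{(3)}\| .
\]
On the other hand, an index in any slot occurs in $\lesssim\rho^{2n}\le\rho^6$ triples of the class. So the same sum is bounded with $\rho^6$ in place of $\gamma$, and with any one argument measured in $\ell_\infty$. Interpolating in that argument with parameter $\frac1{48}$, we get the bound $\gamma\rho^{1/8}$ with that argument in $\ell_{\mathfrak p}$.

By Lemma~\ref{lem:entry} and $\frac{m-1}n-1\ge4s^*$, the part of $\bb C$ that belongs to the class has $|\!|\!|\cdot|\!|\!|$-norm $\lesssim\gamma^{-4s^*}\rho^{-1/8}$. These bounds are summable. Let $\bb C_q$ retain the classes with $\gamma\le2^{q/4}$ and $\rho\le2^{16s^*q}$. Each discarded class has norm $\lesssim2^{-s^*q}\rho^{-1/16}$, which gives the error bound. For two fixed indices, there are $\lesssim(1+q)^2$ admissible levels for the third. Each holds $\lesssim2^{q/4}$ overlapping functions, which are read off from the uniform partitions.

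For $\bb B$, an index occurs in $\lesssim\gamma$ pairs of a class. The same argument applies with Schur's test, and we always retain the rows of the initial condition.
\end{proof}

\subsection{Evaluation of the linear and the convective term}
Let $0<s\le\bar s$ and $\eps\lesssim1$. We call $\bb x$ \emph{$\eps$-sparse} if $\#\supp\bb x\lesssim\eps^{-1/s}$ and $\|\bb x\|_{\mathscr A^s}\lesssim1$. Sums of a bounded number of such vectors are $\eps$-sparse. Since $e_N(\bb x)\le e_N(\bb y)+\|\bb x-\bb y\|$, we have
\begin{equation}\label{sparse}
\|\bb y\|_{\mathscr A^s}\lesssim1,\quad\|\bb x-\bb y\|\lesssim\eps,\quad\#\supp\bb x\lesssim\eps^{-1/s}\quad\Longrightarrow\quad\bb x\text{ is $\eps$-sparse}.
\end{equation}
For $\bb B$, the next routine is that of \cite{CDD01}.

\begin{proposition}\label{prop:apply}
There is a routine, independent of $s$, which for finitely supported $\bb x,\bb y$ approximates within $\eps$ any of $\bb B\bb x$, $\bb B^\top\bb x$, and the vectors obtained by inserting $\bb x$ and $\bb y$ into two slots of $\bb C$. If $\bb x$ and $\bb y$ are $\eps$-sparse, then it takes $\mathcal O(\eps^{-1/s})$ operations, and its output is $\eps$-sparse.
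\end{proposition}

\begin{proof}
Rank the entries of $\bb x$ by decreasing modulus, and let $\bb x_i$ hold those with rank in $[2^i,2^{i+1})$, $i\ge0$. Repeated linear-time selection \cite{BFPRT73} finds these parts in $\mathcal O(\#\supp\bb x)$ operations. From $\|\bb x\|_{\mathscr A^s}\lesssim1$ we get $\|\bb x_i\|_{\ell_\infty}\lesssim2^{-i(s+1/2)}$, and so
\[
\|\bb x_i\|\lesssim2^{-is},\qquad\|\bb x_i\|_{\ell_{\mathfrak p}}\lesssim2^{-i(s+1/96)}.
\]
We split $\bb y$ in the same way. Proposition~\ref{prop:compress} is symmetric in the slots, so it suffices to treat $\bb C(\bb x,\bb y)$ and $\bb B\bb x$. For an integer $L\ge0$ put
\[
\bb z_L:=\sum_{i+j\le L}\bb C_{L-i-j}(\bb x_i,\bb y_j).
\]
Running through all pairs of entries, we compute $\bb z_L$ at a cost of order
\[
\sum_{i+j\le L}2^{i+j}\,2^{(L-i-j)/2}\lesssim(L+1)2^L,
\]
which also bounds its support. The error $\|\bb C(\bb x,\bb y)-\bb z_L\|$ is at most the computable quantity
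\[
\Delta_L:=c\sum_{i,j}2^{-s^*\max(L-i-j,0)}\min\big(\|\bb x_i\|_{\ell_{\mathfrak p}}\|\bb y_j\|,\ \|\bb x_i\|\|\bb y_j\|_{\ell_{\mathfrak p}}\big),
\]
with the terms $i+j>L$ being those that were omitted. Since $\max(i,j)\ge\frac{i+j}2$, the minimum is $\lesssim2^{-(i+j)s'}$ with $s':=s+\frac1{192}$. As $s'<s^*$, we obtain $\Delta_L\lesssim(L+1)2^{-Ls'}$.

The routine returns $\bb z_L$ for the least $L$ with $\Delta_L\le\eps$, or zero if $c\|\bb x\|\|\bb y\|\le\eps$. Because $s'>s$, this $L$ satisfies $(L+1)2^L\lesssim\eps^{-1/s}$. For the same reason, the sequence $(\bb z_L)_L$ shows that $\|\bb C(\bb x,\bb y)\|_{\mathscr A^s}\lesssim1$. By \eqref{sparse} the output is $\eps$-sparse.

For $\bb B\bb x$ we take $\bb z_L:=\sum_{i\le L}\bb B_{L-i}\bb x_i$. Its cost is $\lesssim2^L$, and its error is at most $c\sum_i2^{-s^*\max(L-i,0)}\|\bb x_i\|\lesssim2^{-Ls}$. The conclusion follows in the same way.
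\end{proof}

\subsection{The algorithm and its complexity}
As is customary \cite{CDD01,CDD02}, we assume a routine that for each $\eps>0$ returns a finitely supported $\bb d_\eps$ with $\|\bb d-\bb d_\eps\|\le\eps$. The algorithm is also supplied with a bound $\varrho\ge\|\bb u\|$, and with bounds for the constants in Theorem~\ref{thm:wp} and Proposition~\ref{prop:compress}. For $n=2$, such a $\varrho$ follows from the size of the data.

We use gradient descent for the least squares functional $\frac12\|\bb F(\bb v)\|^2$,
\[
\Phi(\bb v):=\bb v-\varsigma\,D\bb F(\bb v)^\top\bb F(\bb v).
\]
For globally convergent least squares iterations for \eqref{NS} on the continuous level, see \cite{LM21}.

\begin{lemma}\label{lem:start}
Let $\bb F(\bb u)=0$. There are $\varsigma,\delta>0$ and an integer $k$, determined by the supplied bounds, such that
\begin{equation}\label{contr}
\|\Phi^k(\bb v)-\bb u\|\le\tfrac1{12}\|\bb v-\bb u\|\qquad\text{whenever }\|\bb v-\bb u\|\le\delta .
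\end{equation}
A finitely supported $\bb v_0$ with $\|\bb v_0-\bb u\|\le\delta$ can be computed in finitely many operations.
\end{lemma}

\begin{proof}
By \eqref{quad},
\[
\Phi(\bb v)-\bb u=\Big(\Id-\varsigma\,D\bb F(\bb v)^\top D\bb F\big(\tfrac{\bb u+\bb v}2\big)\Big)(\bb v-\bb u).
\]
For $\bb v=\bb u$ and small $\varsigma$, the operator in brackets has norm less than one by Theorem~\ref{thm:wp}. It changes by $\mathcal O(\|\bb v-\bb u\|)$ when $\bb v$ moves, which gives \eqref{contr}.

For $n=2$, the set $\{\bb v\colon\|\bb F(\bb v)\|\le\|\bb F(0)\|\}$ is bounded. With $\bb g:=D\bb F(\bb v)^\top\bb F(\bb v)$,
\[
\bb F(\Phi(\bb v))=\big(\Id-\varsigma\,D\bb F(\bb v)D\bb F(\bb v)^\top\big)\bb F(\bb v)+\varsigma^2\,\bb C(\bb g,\bb g).
\]
On this set, the right-hand side has norm at most $(1-c_1\varsigma+c_2\varsigma^2)\|\bb F(\bb v)\|$ for small $\varsigma$, where $c_1>0$. So for small $\varsigma$ the iterates of $0$ stay in the set, and by \eqref{apost} they converge linearly to $\bb u$. A fixed number of steps, evaluated by Proposition~\ref{prop:apply} with a fixed tolerance, yields $\bb v_0$.

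For $n=3$, let $c_-\|\bb v-\bb u\|\le\|\bb F(\bb v)\|\le c_+\|\bb v-\bb u\|$ for $\|\bb v\|\le\varrho+1$. Run through the finitely supported rational vectors in this ball, and compute $\|\bb F(\bb v)\|$ within $c_-\delta/4$. Accept $\bb v$ if the computed value is at most $3c_-\delta/4$. An accepted vector is within $\delta$ of $\bb u$. Every candidate within $c_-\delta/(2c_+)$ of $\bb u$ is accepted, so the search stops.
\end{proof}

The algorithm alternates descent and coarsening, following \cite{CDD02}. With $\eps_i:=2^{-i}\delta$, for $i=0,1,\dots$ it performs the following two steps.
\begin{enumerate}
\item Using Proposition~\ref{prop:apply} and the data routine, compute $\bb w_i$ such that $\|\bb w_i-\Phi^k(\bb v_i)\|\le\eps_i/12$.
\item Let $\bb v_{i+1}$ consist of the fewest largest entries of $\bb w_i$ for which $\|\bb w_i-\bb v_{i+1}\|\le\eps_i/3$.
\end{enumerate}
Given $\eps<\delta$, it returns $\bb u_\eps:=\bb v_i$ for the first $i$ with $\eps_i\le\eps$.

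\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$, $n\in\{2,3\}$, be a Lipschitz polytope, let $\nu,T,\bar s>0$, and let $(f,u_0)\in\mathscr F$. If $n=3$, assume that \eqref{NS} has a strong solution. Then for every $\eps<\delta$ the algorithm returns a divergence-free spline $u_\eps$, with coefficient vector $\bb u_\eps$, such that
\[
\|u-u_\eps\|_X\eqsim\|\bb u-\bb u_\eps\|\le\eps,\qquad\#\supp\bb u_\eps\le\min\{N\colon e_N(\bb u)\le\eps/6\}.
\]
Suppose that, for some $s\in(0,\bar s]$, we have $\bb u\in\mathscr A^s$ and the data routine takes $\mathcal O(\eps^{-1/s})$ operations. Then the algorithm takes
\[
\mathcal O(\eps^{-1/s})
\]
operations. It does not need to know $s$.
\end{theorem}

\begin{proof}
Suppose that $\|\bb v_i-\bb u\|\le\eps_i$, which holds for $i=0$. By \eqref{contr}, $\|\bb w_i-\bb u\|\le\eps_i/6$, and so $\|\bb v_{i+1}-\bb u\|\le\eps_{i+1}$. If $e_N(\bb u)\le\eps_i/6$, then $e_N(\bb w_i)\le\eps_i/3$, whence $\#\supp\bb v_{i+1}\le N$. In the last pass $\eps_i>\eps$, which proves the first statement.

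Now let $\bb u\in\mathscr A^s$. The bound just proved gives $\#\supp\bb v_i\lesssim\eps_i^{-1/s}$, so that $\bb v_i$ is $\eps_i$-sparse by \eqref{sparse}. The assumption on the data routine implies $\bb d\in\mathscr A^s$. Hence $\bb d_{c\eps_i}$ is $\eps_i$-sparse for any fixed $c>0$.

The vector $\Phi^k(\bb v_i)$ is obtained from $\bb v_i$ and $\bb d$ by a fixed number of linear combinations and of operations covered by Proposition~\ref{prop:apply}. These are all Lipschitz continuous on bounded sets. So in step (1) it suffices to carry out each of them with tolerance $c\eps_i$, for a fixed small $c$. By Proposition~\ref{prop:apply}, all intermediate vectors are $\eps_i$-sparse, and step (1) costs $\mathcal O(\eps_i^{-1/s})$ operations. Step (2) costs $\mathcal O(\#\supp\bb w_i)$ operations by bisection with linear-time selection, cf.~\cite{PP20}. These costs form a geometric series, and the cost of finding $\bb v_0$ does not depend on $\eps$.
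\end{proof}

\begin{remark}
The constant in the cost bound depends on $\Omega$, $\nu$, $T$, $\bar s$, $s$, $\varrho$, $\|\bb u\|_{\mathscr A^s}$ and the data routine. For $n=3$ it also includes the cost of the search for $\bb v_0$, which depends on $u$ and for which we give no bound. That search serves only to make the theorem free of an initial guess. Any other method that reaches the fixed accuracy $\delta$ can replace it, because \eqref{apost} certifies the result.
\end{remark}

\begin{remark}
In the situation of Corollary~\ref{cor:polygon}, and with a matching data routine, the flow in an arbitrary polygon is computed to accuracy $\eps$ in $\mathcal O(\eps^{-1/\bar s})$ operations, for any prescribed $\bar s$. On dropping $C$, Theorem~\ref{thm:main} applies to the no-slip Stokes equations for all data in both dimensions. Then \eqref{contr} holds for every $\delta$, and one can start from $\bb v_0=0$.
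\end{remark}

\end{document}
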